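\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ap}{\mathbb{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\title[Property (T) and higher-rank graphs]{Property (T) for the simple groups of higher-rank graphs arising from affine buildings}
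\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{22D55 (primary); 20E32, 20E42, 22A22 (secondary)}
\keywords{$k$-graph; topological full group; property (T); affine building; $\tilde A_2$-group}

\begin{abstract}
A group acting freely and cocompactly on a thick regular affine building determines an infinite simple group of homeomorphisms of the boundary, in the style of Thompson's group $V$. We show that this simple group has Kazhdan's property~(T) if and only if the building has dimension at least two. The building may be irreducible and exotic; in particular, the simple group of the $2$-graph of every $\tilde A_2$-group is Kazhdan. We give two combinatorial conditions on a finite $k$-graph that together imply property~(T), and verify them in a singly connected cover.
\end{abstract}

\maketitle

\section{Introduction}

Higher-rank graphs, or $k$-graphs, were defined in \cite{KP} to capture the combinatorics behind the $C^*$-algebras that Robertson and Steger \cite{RS1} attached to groups acting on $\tilde A_2$-buildings. They have also become a supply of infinite simple groups. The homeomorphisms of the infinite path space that locally exchange one finite prefix for another form a topological full group \cite{Ma,LV,LSV}, whose alternating subgroup is simple when the action is minimal \cite{Ne}. Thompson's group $V$ comes from a $1$-graph, and Brin's group $nV$ \cite{Br} comes from a product of $n$ copies of that graph.

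Which of these groups have Kazhdan's property~(T)? For $1$-graphs, none do: they have the Haagerup property \cite{Fa,Ma}. In higher rank, Kato \cite{Ka} established property FA for $nV$. The closest earlier work is the recent theorem of Fournier-Facio, Sauer and Schesler \cite{FSS} that $nV$ has property~(T) for all sufficiently large $n$. That theorem concerns products with many factors, whereas the $k$-graphs with which the subject began come from irreducible buildings and have rank two. Property~(T) for the lattice acting on the building does not decide the matter, because the lattice is only a subgroup of the full group. As far as we know, the question was open for every irreducible building of dimension at least two.

Our main result, Theorem~\ref{thm:main}, answers it in all types and dimensions. Let $\Gamma$ be a type-rotating group acting cocompactly on a thick, locally finite, regular affine building, with no nontrivial element fixing a chamber pointwise. Then the alternating full group of the action of $\Gamma$ on the chambers at infinity has property~(T) exactly when the building has dimension at least two. We need neither large thickness nor an algebraic origin for the building, and we do not use property~(T) for $\Gamma$. The theorem applies to the $2$-graphs of all $\tilde A_2$-groups (Corollary~\ref{cor:triella}), whose groups are not Brin--Thompson groups (Remark~\ref{rmk:new}).

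The geometric idea comes from Brownlowe, Kumjian, Pask and Sims \cite{BKPS}. They present the $2$-graph of an $\tilde A_2$-group as a quotient of a singly connected $2$-graph built from pairs of group elements, so that a path is determined by its endpoints and the value of a group-valued cocycle. They use this to prove embeddability in the fundamental groupoid. We construct such a cover for a building of any type (Proposition~\ref{prop:cover}) and put it to a different use. Moves are chosen in the finite quotient, where they define elements of the full group. They are compared in the cover, where they trace out segments in apartments and convexity is available. This shows that the quotient is \emph{readable} and \emph{routable}: roughly, it takes only polynomially many parallel moves to inspect, or to permute, the exponentially many paths of a given degree. Theorem~\ref{thm:criterion} says that these two conditions imply property~(T). Type $\tilde A_2$ turns out to be the critical case. It is the only type of rank at least two in which a root is proportional to the functional measuring volume growth, and Section~\ref{sec:A2} treats it separately.

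The proof of Theorem~\ref{thm:criterion} borrows several tools. These are harmonic cocycles \cite{Mok,KS,Sh}, Barrington's use of commutators in $\Alt(5)$ to compute intersections \cite{Ba}, the isolation lemma of Valiant and Vazirani \cite{VV}, and the orthogonal decomposition of a function of independent variables \cite{ES}. Lemma~\ref{lem:boolean} is in the spirit of Kassabov's estimates for large powers of finite groups \cite{Kas}. Routing through a random intermediate point is due to Valiant and Brebner \cite{VB}. Remark~\ref{rmk:open} lists what we do not know.

\section{Background and preliminary results}

\subsection{Higher-rank graphs}

We write $\eps_1,\dots,\eps_k$ for the generators of $\NN^k$, and $\one$ for their sum. A \emph{$k$-graph} is a countable category $\Lambda$ with a functor $d:\Lambda\to\NN^k$ such that each path $\lambda$ of degree $m+n$ factors uniquely as $\mu\nu$ with $d(\mu)=m$ and $d(\nu)=n$. We put $\Lambda^n=d^{-1}(n)$, and $u\Lambda^n v$ denotes the paths in $\Lambda^n$ with range $u$ and source $v$. The infinite path space $X=\Lambda^\infty$ \cite{KP} has a basis of cylinders $Z(\lambda)=\{\lambda y : r(y)=s(\lambda)\}$. We write $x(0,n)$ for the prefix of $x$ of degree $n$. Distinct paths of the same degree have disjoint cylinders.

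We call $\Lambda$ \emph{admissible} if every $\Lambda^n$ is finite, every $u\Lambda^n$ and every $u\Lambda v$ is nonempty, and $|\Lambda^{\eps_1}u|\ge2$ for every vertex $u$. Then $X$ is compact and $|\Lambda^{j\eps_1}u|\ge 2^j$.

Suppose that a group $\Gamma$ acts on a $k$-graph $\Sigma$, freely on its vertices. Then $\Lambda=\Gamma\backslash\Sigma$ is a $k$-graph and $\Sigma\to\Lambda$ is a \emph{covering}: a path lifts uniquely once a lift of its range, or of its source, is given. Fix a lift $c_u$ of each vertex $u$. The lift of $\lambda$ with range $c_{r(\lambda)}$ has source $\gamma_\lambda c_{s(\lambda)}$ for a unique $\gamma_\lambda\in\Gamma$, and $\lambda\mapsto\gamma_\lambda$ is a cocycle. Following \cite{BKPS}, $\Sigma$ is \emph{singly connected} if its paths are determined by their ranges and sources. In that case the cocycle is injective on each $u\Lambda v$; that is, it is \emph{essential}.

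\subsection{Alternating groups}

Let $\Lambda$ be admissible. A \emph{basic map} is a map $\lambda y\mapsto\mu y$, where $s(\lambda)=s(\mu)$. We write $\theta_\mu$ for the basic map $y\mapsto\mu y$. A \emph{partial symmetry} is a homeomorphism between clopen subsets of $X$ that is a finite union of basic maps. Partial symmetries are closed under composition, inversion and restriction to clopen sets.

Suppose that $\theta,\theta'$ are partial symmetries with domain $Y$, and that $Y,\theta Y,\theta'Y$ are disjoint. The homeomorphism that acts by $x\mapsto\theta x\mapsto\theta'x\mapsto x$ for $x\in Y$, and fixes all other points, is called a \emph{$3$-cycle}. It is \emph{basic} if it has the form $\lambda_1y\mapsto\lambda_2y\mapsto\lambda_3y\mapsto\lambda_1y$. Every $3$-cycle is a product of basic ones, which can be taken to involve arbitrarily small cylinders.

For a nonempty clopen set $U\subseteq X$, let $\A(\Lambda,U)$ be the group generated by the $3$-cycles supported in $U$. This is Nekrashevych's alternating group of the groupoid of germs of partial symmetries of $U$.

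\begin{lem}\label{lem:room}
Let $\Lambda$ be admissible and let $U\subseteq X$ be a nonempty clopen set.
\begin{enumerate}[(i)]
\item For each $r$, there are $r$ partial symmetries with domain $X$ and disjoint ranges in $U$.
\item Every partial symmetry between proper clopen subsets of $U$ extends to an element of $\A(\Lambda,U)$.
\item The group $\A(\Lambda,U)$ is infinite and simple.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We may assume that $U=Z(v)$ for a vertex $v$. For large $j$, some $r|\Lambda^0|$ paths in $\Lambda^{j\eps_1}v$ have a common range $u$. Prefixing a path in $v\Lambda u$ gives $r|\Lambda^0|$ disjoint copies of $Z(v)$ in $Z(v)$. Each $Z(u')$ embeds in $Z(v)$, and $X=\bigsqcup_{u'}Z(u')$.

(ii) Let $\theta:Y\to Y'$ be the given map. If $Y\cap Y'=\emptyset$ and $Y\cup Y'\ne U$, then (i) provides a third copy of $Y$, so $\theta$ extends to a $3$-cycle. In general, choose disjoint nonempty clopen sets $Y_1\subseteq U\setminus Y$ and $Y_2\subseteq U\setminus Y'$. Factoring $\theta$ through copies of $Y$ properly contained in $Y_1$ and in $Y_2$ writes it as a composite of three maps of the first kind.

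(iii) By (i), the group is infinite and the groupoid of germs is minimal. The alternating group of a minimal groupoid of germs is simple \cite[Theorem~1.1]{Ne}.
\end{proof}

\subsection{Property (T)}

For an affine isometric action of a group on a Hilbert space, write $g\cdot\xi=\pi(g)\xi+b(g)$. Moving the origin changes $\|b(g)\|$ by a bounded amount. We use the following theorem of Mok, Korevaar--Schoen and Shalom \cite{Mok,KS,Sh}; see also \cite{Oz}.

\begin{thm}\label{thm:harmonic}
Let $D$ be a group without property~(T), generated by a finite symmetric set $S$. Then $D$ has an affine isometric action on a Hilbert space with $b\ne0$ and $\sum_{s\in S}b(s)=0$.
\end{thm}

For such an action, the mean of $\|b(s_1\cdots s_n)\|^2$ over $S^n$ is $n$ times the mean of $\|b(s)\|^2$ over $S$. So $D$ has property~(T) provided that, for every affine isometric action, the maximum of $\|b\|$ on the ball of radius $n$ is $o(\sqrt n)$.

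\section{A criterion for property (T)}\label{sec:criterion}

Throughout this section, $\Lambda$ is an admissible $k$-graph.

\begin{dfn}
A \emph{recoding} is an injection $\Phi:X\to X$ of the form $\Phi(\lambda y)=\kappa(\lambda)y$, where $\kappa:\Lambda^m\to\Lambda^{m'}$ is injective and preserves sources. The \emph{$\Phi$-itinerary} of $x$ of length $T$ is the sequence $(\Phi^t(x)(0,m))_{0\le t\le T}$. We call $\Lambda$ \emph{readable} if there are finitely many recodings and an integer $C$ such that, for every $j\ge1$, the itineraries of $x$ of length $Cj$ determine $x(0,j\one)$.
\end{dfn}

\begin{dfn}\label{dfn:routable}
We call $\Lambda$ \emph{routable} if there is an integer $C$ with the following property. Let $j\ge1$, and let $\kappa$ be a source-preserving injection from a subset of $\Lambda^{j\eps_1}$ into $\Lambda^{j\eps_1}$. Then there exist $N\in\NN^k$, an integer $T\le Cj$, and degrees $n_0,\dots,n_T\le Cj\one$ such that each pair $(\lambda,\eta)$ with $\lambda\in\dom\kappa$ and $\eta\in s(\lambda)\Lambda^N$ can be assigned a random sequence of paths $\mu_t\in\Lambda^{n_t}$, $0\le t\le T$, satisfying:
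\begin{enumerate}[(a)]
\item $\mu_0=\lambda\eta$ and $\mu_T=\kappa(\lambda)\eta$;
\item for each $t<T$, we have $\mu_t=\zeta\rho$ and $\mu_{t+1}=\zeta'\rho$ for some $\zeta,\zeta',\rho$ with $d(\zeta),d(\zeta')\le C\one$; and
\item for each $t$ and each $\mu\in\Lambda^{n_t}$, we have $\sum_{(\lambda,\eta)}\Pr(\mu_t=\mu)\le C$.
\end{enumerate}
We call the pairs \emph{tokens}, the sequences \emph{routes}, and the sums in (c) \emph{loads}.
\end{dfn}

\begin{thm}\label{thm:criterion}
Let $\Lambda$ be an admissible $k$-graph that is readable and routable. Then $\A(\Lambda,U)$ has property~(T) for every nonempty clopen set $U\subseteq X$.
\end{thm}

We fix $U$ and write $D=\A(\Lambda,U)$. The plan is to find $2^j$ commuting copies of $D$ in $D$ such that any simultaneous choice of generators, one in each copy, moves the origin by an amount polynomial in $j$. Averaging over these choices then yields a point that one of the copies barely moves.

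\subsection{Lengths of partial symmetries}

By Lemma~\ref{lem:room}(i), we can fix five disjoint copies of $X$ in $U$. We call them \emph{sheets}, and write their points as $(x,i)$ with $1\le i\le5$. For $a\in\Alt(5)$ and a clopen set $Y\subseteq X$, let $a_Y\in D$ send $(x,i)$ to $(x,a(i))$ for $x\in Y$, and fix all other points. For a partial symmetry $\theta$, let $c(\theta)\in D$ be the $3$-cycle
\[
(\theta x,1)\mapsto(x,2)\mapsto(x,3)\mapsto(\theta x,1)\qquad(x\in\dom\theta),
\]
and put $\hat\theta=c(\theta)(1\,3\,2)_X$. Then $\hat\theta$ is supported on the first three sheets, and $\hat\theta(x,1)=(\theta x,1)$ for $x\in\dom\theta$.

A \emph{length} is a function $L:D\to[0,\infty]$ such that $L(gh)\le L(g)+L(h)$, $L(g^{-1})=L(g)$, and $L(a_X)=0$ for all $a\in\Alt(5)$. Given a length, we put
\[
L(\theta)=L(c(\theta))=L(\hat\theta)\qquad\text{and}\qquad L(Y)=\max_{a\in\Alt(5)}L(a_Y).
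\]
We use the following facts about $\Alt(5)$. Every element is a commutator, a product of at most two involutions, and a product of at most two $3$-cycles; and all $3$-cycles are conjugate.

\begin{lem}\label{lem:calculus}
There is an absolute constant $C_0$ such that every length $L$ satisfies the following.
\begin{enumerate}[(i)]
\item If $\theta,\theta'$ have disjoint domains and disjoint ranges, then $L(\theta\cup\theta')\le L(\theta)+L(\theta')$.
\item If $\theta$ is the restriction of $\theta_r\cdots\theta_1$ to a clopen subset $Y$ of its domain, then $L(\theta)\le2\sum_iL(\theta_i)+L(Y)$.
\item $L(\theta^{-1}(Y))\le C_0(L(\theta)+L(Y))$ for all $\theta$ and $Y$.
\item Suppose that $\theta,\theta'$ have domain $Y$ and determine a $3$-cycle. Its copy $g$ on the first sheet satisfies $L(g)\le C_0(L(Y)+L(\theta)+L(\theta'))$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We have $c(\theta\cup\theta')=c(\theta)c(\theta')$.

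(ii) Put $g=\hat\theta_r\cdots\hat\theta_1$. Then $g(1\,4\,5)_Yg^{-1}$ cycles $(\theta x,1)$, $(x,4)$ and $(x,5)$ for $x\in Y$. Its conjugate by $((2\,4)(3\,5))_X$ is $c(\theta)$.

(iii) Put $Y'=\theta^{-1}(Y)$. The group generated by $c(\theta)$ and $(1\,4\,5)_Y$ acts as $\Alt(5)$ on the quintuples
\[
\{(\theta x,1),(x,2),(x,3),(\theta x,4),(\theta x,5)\}\qquad(x\in Y'),
\]
and acts through an abelian group elsewhere. Its order is bounded, so some word of bounded length in these generators is the $3$-cycle on the triples $\{(\theta x,1),(x,2),(\theta x,4)\}$, $x\in Y'$. The conjugates of that $3$-cycle by powers of $(2\,3\,5)_X$ generate a copy of $\Alt(5)$ containing $(2\,3\,5)_{Y'}$. This bounds $L(Y')$.

(iv) The elements $(1\,2\,3)_Y$, $c(\theta)$ and $c(\theta')$ generate a copy of $\Alt(5)$ containing $g$.
\end{proof}

Fix $m_0$ such that $U$ is a union of at least four cylinders of degree $m_0\one$. For each union $Y$ of at most three of them, use Lemma~\ref{lem:room}(ii) to fix $k_Y\in D$ with $k_Y(x)=(x,1)$ for $x\in Y$.

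\begin{lem}\label{lem:fg}
The group $D$ is finitely generated.
\end{lem}
\begin{proof}
Let $D_0$ be generated by the $k_Y$, the $a_{Z(u)}$ for vertices $u$ and $a\in\Alt(5)$, and the $c(\theta_e^{\pm1})$ for edges $e$. Let $L$ be the length that is $0$ on $D_0$ and $\infty$ elsewhere. By Lemma~\ref{lem:calculus}(iii) and induction, $L$ vanishes on cylinders. By (ii) it vanishes on basic maps, and by (iv) it vanishes on basic $3$-cycles on the first sheet. Finally, $D$ is generated by basic $3$-cycles that some $k_Y$ conjugates onto the first sheet. So $D_0=D$.
\end{proof}

\subsection{Polynomial bounds}

For the rest of the section, fix an affine isometric action of $D$ on a Hilbert space. Take as origin a fixed point of the finite group $\{a_X:a\in\Alt(5)\}$. Then $L(g)=\|b(g)\|$ is a length. Implied constants may depend on the action and on our fixed choices, but not on the parameters $j$ and $n$.

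\begin{lem}\label{lem:boolean}
If $L(Y_i)\le B$ for $1\le i\le r$, then $L(Y)\le50(r+1)^4B$ for every $Y$ in the Boolean algebra generated by $Y_1,\dots,Y_r$.
\end{lem}
\begin{proof}
Complementation preserves $L$. Since $[a_Y,a'_{Y'}]=[a,a']_{Y\cap Y'}$, we have $L(Y\cap Y')\le2L(Y)+2L(Y')$. Bracketing evenly, an intersection of $m$ sets of length at most $B'$ has length at most $4m^2B'$. For an involution $a$ we have $a_{Y\triangle Y'}=a_Ya_{Y'}$, so any symmetric difference of the $Y_i$ has length at most $2rB$.

Label the atoms of the Boolean algebra by distinct vectors in $\FF_2^r$, according to which $Y_i$ contain them. Choose $m\in\{1,\dots,r+1\}$ uniformly, and then choose an affine map $h:\FF_2^r\to\FF_2^m$ uniformly. Let $Y_h$ be the union of the atoms on which $h$ vanishes. By the first paragraph, $L(Y_h)\le8(r+1)^3B$.

Let $J$ be a nonempty set of atoms. With probability $1/(r+1)$ we have $2^{m-2}<|J|\le2^{m-1}$. Given this, pairwise independence shows that $Y_h$ contains exactly one member of $J$ with probability at least $|J|2^{-m}(1-|J|2^{-m})\ge1/8$.

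Now fix an involution $a\in\Alt(5)$. The elements $a_Y$ form a finite abelian group, which has a fixed point $\xi$. Its characters are the maps $a_Y\mapsto(-1)^{n(Y,J)}$, where $J$ is a set of atoms and $n(Y,J)$ counts the members of $J$ contained in $Y$. Decompose $\xi=\sum_J\xi_J$ accordingly. Since $b(a_Y)=\xi-\pi(a_Y)\xi$,
\[
L(a_Y)^2=4\sum_{n(Y,J)\text{ odd}}\|\xi_J\|^2\le4\sum_{J\ne\emptyset}\|\xi_J\|^2\le8(r+1)\,\EE\big[L(a_{Y_h})^2\big].
\]
Hence $L(Y)\le2\sqrt{8(r+1)}\cdot8(r+1)^3B\le50(r+1)^4B$.
\end{proof}

\begin{prop}\label{prop:poly}
Suppose that $\Lambda$ is readable and routable.
\begin{enumerate}[(i)]
\item Every union $Y$ of cylinders of degree at most $j\one$ satisfies $L(Y)=O(j^5)$.
\item For every $\kappa$ as in Definition~\ref{dfn:routable}, the partial symmetry $\theta^\kappa:\lambda y\mapsto\kappa(\lambda)y$ satisfies $L(\theta^\kappa)=O(j^8)$.
\end{enumerate}
\end{prop}
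\begin{proof}
(i) Let $\Phi$ be one of the given recodings, defined on $\Lambda^m$. Its domain is $X$, so $L(\Phi^t)\le2tL(\Phi)$ by Lemma~\ref{lem:calculus}(ii). By part (iii) of that lemma, the sets $\Phi^{-t}(Z(\lambda))$ with $\lambda\in\Lambda^m$ and $t\le Cj$ have length $O(j)$. As $\Phi$ varies there are $O(j)$ such sets. By readability, the Boolean algebra they generate contains $Y$. Now apply Lemma~\ref{lem:boolean}.

(ii) Say that two routes \emph{meet} if they visit the same path at the same time. Take any set of tokens and choose their routes independently. Activate each token independently with probability $\epsilon=1/(2C(T+1))$. Given the route of one token, condition (c) shows that the expected number of other active routes meeting it is at most $1/2$. So each token is active, and met by no other active route, with probability at least $\epsilon/2$. Hence some proportion at least $\epsilon/2$ of the tokens can be given routes that do not meet. There are $e^{O(j)}$ tokens in all. Repeating the argument therefore partitions them into $O(j^2)$ classes, within each of which the routes do not meet.

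Fix a class. For each $t$, the maps $\mu_ty\mapsto\mu_{t+1}y$ for the tokens in the class have disjoint domains and disjoint ranges. So their union is a partial symmetry $\theta_t$. By (b), it is a disjoint union of boundedly many restrictions of basic maps from a fixed finite set. Each restriction is to a union of cylinders of degree at most $Cj\one$. Thus $L(\theta_t)=O(j^5)$, by (i) and Lemma~\ref{lem:calculus}. The composite of the $\theta_t$ is the part of $\theta^\kappa$ belonging to this class, and it has length $O(j^6)$. Summing over the classes gives the result.
\end{proof}

\subsection{Growth of affine actions}

Fix a vertex $v$ and a partial symmetry $\iota$ from $U$ into $Z(v)$. For $w\in\Lambda v$ and $g\in D$, let $g^w\in D$ act by
\[
(w\iota(x),1)\mapsto(w\iota(gx),1)\qquad(x\in U),
\]
and fix all other points. Each map $g\mapsto g^w$ is a homomorphism. The images for distinct $w\in\Lambda^{j\eps_1}v$ have disjoint supports, so they commute. By Lemma~\ref{lem:fg}, we can fix a finite symmetric generating set $S$ of $D$ such that $\iota s\iota^{-1}$ is a basic $3$-cycle for each $s\in S$.

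\begin{prop}\label{prop:local}
Suppose that $\Lambda$ is readable and routable. If $g\in D$ has word length at most $n$, where $n\ge2$, then $L(g^v)=O((\log n)^8)$.
\end{prop}
\begin{proof}
Put $j=\lceil2\log_2n\rceil$ and $M=\Lambda^{j\eps_1}v$, so that $|M|\ge n^2$. We first claim that
\begin{equation}\label{eq:parallel}
B:=\max\Big\{L\Big(\prod_{w\in M}h_w^w\Big):h_w\in S\cup\{1\}\Big\}=O(j^8).
\end{equation}
It suffices to bound $L(\prod_{w\in I}s^w)$ for $s\in S$ and $I\subseteq M$. Let $\iota s\iota^{-1}$ cycle the prefixes $\lambda_1,\lambda_2,\lambda_3$. By Lemma~\ref{lem:calculus}(iv) and Proposition~\ref{prop:poly}(i), it is enough to bound the length of
\[
\theta:w\lambda_1y\mapsto w\lambda_iy\qquad(w\in I)
\]
for $i=2,3$. Refactorise $w\lambda_1=\zeta\tilde w$ and $w\lambda_i=\zeta'\tilde w'$ with $\tilde w,\tilde w'\in\Lambda^{j\eps_1}$. There are boundedly many possible pairs $(\zeta,\zeta')$. On the $w$ giving a fixed pair, $\tilde w\mapsto\tilde w'$ is a source-preserving injection $\kappa$. The corresponding part of $\theta$ is $\theta_{\zeta'}\theta^\kappa\theta_\zeta^{-1}$. So \eqref{eq:parallel} follows from Proposition~\ref{prop:poly} and Lemma~\ref{lem:calculus}.

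Now choose the $h_w$ independently and uniformly from $S\cup\{1\}$, and put
\[
F=\Big(\prod_{w\in M}h_w^w\Big)\cdot0,\qquad \xi_w=\EE\Big[\Big(\prod_{w'\ne w}h_{w'}^{w'}\Big)\cdot0\Big].
\]
Then $\|F\|\le B$ and $\|\xi_w\|\le B$. Since the factors commute and act affinely, $\EE[F\mid h_w]=h_w^w\cdot\xi_w$. The random vectors $\EE[F\mid h_w]-\EE F$ are the projections of $F$ onto mutually orthogonal subspaces. By Bessel's inequality, some $w$ therefore satisfies
\[
\EE\,\|h_w^w\cdot\xi_w-\EE F\|^2\le B^2/|M|\le B^2/n^2.
\]
For this $w$, each $s^w$ with $s\in S$ moves $\xi_w$ by at most $2\sqrt{|S|+1}\,B/n$. So $g^w$ moves $\xi_w$ by $O(B)$, and $L(g^w)=O(B)$.

Finally, write $w=e_1\cdots e_j$ as a product of edges. The element $\hat\theta_{e_1}\cdots\hat\theta_{e_j}$ has length $O(j)$ and conjugates $g^v$ to $g^w$. Hence $L(g^v)=O(j^8)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
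Let $Y$ be a proper clopen subset of $U$. By Lemma~\ref{lem:room}(ii), some element of $D$ agrees with $x\mapsto(\iota(x),1)$ on $Y$. It conjugates every $g$ supported in $Y$ to $g^v$. So Proposition~\ref{prop:local} gives
\begin{equation}\label{eq:supported}
L(g)=O((\log n)^8)\quad\text{if $g$ has word length $O(n)$ and is supported in $Y$,}
\end{equation}
with a constant depending on $Y$.

Now let $g$ be any element of word length at most $n$. Each generator acts by basic maps on the cylinders of some fixed degree. So $g$ restricts to a basic map $\lambda y\mapsto\mu y$ with $m_0\one\le d(\lambda),d(\mu)\le C'n\one$, where $C'$ is a constant. Let $k_\lambda$ be the element $k_Y$ for $Y=Z(\lambda(0,m_0\one))$. Let $h_\lambda$ be the product of the elements $\widehat{\theta_e^{-1}}$ that delete the edges of $\lambda$ one at a time. Then $h_\lambda k_\lambda(\lambda y)=(y,1)$. Define $k_\mu$ and $h_\mu$ in the same way. The element
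\[
g'=h_\mu k_\mu\,g\,k_\lambda^{-1}h_\lambda^{-1}
\]
fixes $Z(s(\lambda))\times\{1\}$ pointwise. Thus $g'$, $h_\lambda$ and $h_\mu$ have word length $O(n)$, and each is supported in one of finitely many proper clopen subsets of $U$. The elements $k_\lambda$ and $k_\mu$ lie in a fixed finite set. So \eqref{eq:supported} gives $L(g)=O((\log n)^8)$. This is $o(\sqrt n)$, and Theorem~\ref{thm:harmonic} shows that $D$ has property~(T).
\end{proof}

\section{Affine buildings}\label{sec:buildings}

Let $\Delta$ be a thick, locally finite affine building of dimension $k$, with its complete system of apartments. We assume that $\Delta$ is \emph{regular}: the number $q_s+1$ of chambers on a panel depends only on its type $s$. This is automatic if no factor of $\Delta$ is a tree \cite{Pa}. Let $\Omega$ be the space of chambers at infinity.

For a group $\Gamma$ acting on $\Delta$, let $\A(\Gamma,\Omega)$ be the alternating full group of its action on $\Omega$. It is generated by the $3$-cycles $\omega\mapsto\gamma\omega\mapsto\gamma'\omega\mapsto\omega$, $\omega\in Y$, where $\gamma,\gamma'\in\Gamma$ and $Y,\gamma Y,\gamma'Y$ are disjoint clopen sets. The term \emph{type-rotating} is recalled below; type-preserving automorphisms are always type-rotating.

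\begin{thm}\label{thm:main}
Let $\Gamma$ be a group of type-rotating automorphisms of $\Delta$ with finitely many orbits of chambers. Suppose that no nontrivial element of $\Gamma$ fixes a chamber pointwise. Then $\A(\Gamma,\Omega)$ is a finitely generated infinite simple group, and it has property~(T) if and only if $k\ge2$.
\end{thm}

We fix such a group $\Gamma$ for the rest of the paper. The proof is completed in Section~\ref{sec:A2}.

\subsection{Building basics}

Our references are \cite{AB,Pa}. The model apartment $\Ap$ has walls $\{\alpha=h\}$, where $h\in\ZZ$ and $\alpha$ runs over the positive roots $R^+$ of a reduced root system. Let $\Cc$ be the closed dominant cone, let $a_0\subseteq\Cc$ be the alcove with vertex $0$, and let $W$ be the affine Weyl group.

Let $P$ be the lattice that is the coroot lattice in each factor of type $\tilde A_1$ or $\tilde C_r$ ($r\ge2$), and the coweight lattice in each other factor. Then $P\cap\Cc$ is a free abelian monoid of rank $k$. We identify it with $\NN^k$, and $P$ with $\ZZ^k$. Write $\tau_p$ for translation by $p\in P$, and let $\widetilde W$ be generated by $W$ and these translations. The stabiliser of $a_0$ in $\widetilde W$ permutes the types and preserves the numbers $q_s$. A map is \emph{type-rotating} if it permutes types in one of these ways. Each wall $H$ has a well-defined parameter $q_H$, which is invariant under $\widetilde W$.

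A \emph{chart} is a type-rotating isomorphism from $\Ap$ onto an apartment. A \emph{pointed chamber} is the restriction of a chart to $a_0$. The group $\Gamma$ acts freely on pointed chambers, with finitely many orbits. Any two pointed chambers can be written as $c=f|_{a_0}$ and $c'=f\circ w|_{a_0}$, for a chart $f$ and a unique $w=\delta(c,c')\in\widetilde W$. We abbreviate $f\circ\tau_p|_{a_0}$ to $f[p]$. Let $\ell(w)$ be the number of walls separating $a_0$ from $wa_0$, so that $\ell(\tau_p)=\sum_{\alpha\in R^+}|\alpha(p)|$.

By a \emph{convex set} we mean an intersection of closed half-apartments of $\Ap$ that contains an alcove, and $\conv$ denotes the corresponding hull. A wall \emph{cuts} a convex set if it meets its interior. We use four standard facts. The first three are in \cite[Chapters 3--5]{AB}, the second being Theorem~5.73 there; for the last, see \cite[\S1]{Par}.
\begin{enumerate}[(B1)]
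\item If $\ell(ww')=\ell(w)+\ell(w')$, then $\delta(c,c'')=ww'$ if and only if there is $c'$ with $\delta(c,c')=w$ and $\delta(c',c'')=w'$. Such a $c'$ is unique.
\item If $(c_w)$ is a family of pointed chambers indexed by a subset of $\widetilde W$, and $\delta(c_w,c_{w'})=w^{-1}w'$ for all $w,w'$, then some chart $f$ satisfies $f\circ w|_{a_0}=c_w$ for all $w$.
\item If two charts agree on an alcove, then the set of points at which they agree is convex.
\item Two sectors based at the same special vertex, with opposite germs there, lie in a common apartment.
\end{enumerate}
For a convex set $K$, a \emph{$K$-chart} is the restriction of a chart to $K$.

\begin{lem}\label{lem:count}
Let $K\subseteq K'$ be convex sets, and suppose that only finitely many walls cut $K'$ but not $K$. Then every $K$-chart extends to exactly $\prod_Hq_H$ different $K'$-charts, where $H$ runs over those walls.
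\end{lem}
\begin{proof}
If $K\ne K'$, there are adjacent alcoves $a'\subseteq K$ and $a\subseteq K'$ with $a\not\subseteq K$. The wall $H$ between them is the only wall that cuts $\conv(K\cup a)$ but not $K$. An extension of a $K$-chart $f$ must send $a$ to one of the $q_H$ chambers other than $f(a')$ on the panel $f(a\cap a')$. Since $K$ lies on one side of $H$, (B1) shows that every such choice preserves $\delta$. By (B2) and (B3), each choice extends uniquely to $\conv(K\cup a)$. The result follows by induction.
\end{proof}

For $n\in\NN^k$, let $q_n$ be the product of the $q_H$ over the walls separating $a_0$ from $a_0+n$. By Lemma~\ref{lem:count}, this is the number of $c'$ with $\delta(c,c')=\tau_n$ for given $c$. It is also the number of such $c$ for given $c'$. We have
\[
q_n=e^{\chi(n)},\qquad\text{where}\quad\chi=\sum_{\alpha\in R^+}\varpi_\alpha\,\alpha
\]
and $\varpi_\alpha>0$ is the mean of $\log q_H$ over a period of the walls $\{\alpha=h\}$.

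\begin{lem}\label{lem:directions}
Suppose that $k\ge2$, and let $\alpha\in R^+$. Unless $\Delta$ has type $\tilde A_2$ and $\alpha$ is the highest root, there exists $v\in P$ with $\alpha(v)\ge1$ and $\chi(v)\le0$.
\end{lem}
\begin{proof}
If $\alpha$ is not proportional to $\chi$, then $\{\alpha>0,\ \chi<0\}$ is a nonempty open cone, so it meets $P$. A simple reflection $s_i$ permutes $R^+\setminus\{\alpha_i\}$ and preserves the weights $\varpi$. Hence $\chi(\alpha_i^\vee)=2\varpi_{\alpha_i}>0$. So a positive root proportional to $\chi$ is positive on every simple coroot. This forces the root system to be irreducible, and the root to be its highest root or its highest short root. By the tables in \cite{Bou}, such a root is positive on every simple coroot only in types $A_1$ and $A_2$.
\end{proof}

\subsection{The covering $k$-graph}

In analogy with the $2$-graph $\Sigma_\Tt$ of \cite[\S5]{BKPS}, define
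\[
\Sigma=\{(c,c'):\delta(c,c')=\tau_n\text{ for some }n\in\NN^k\}.
\]
Put $r(c,c')=c$, $s(c,c')=c'$, $d(c,c')=n$ and $(c,c')(c',c'')=(c,c'')$.

\begin{prop}\label{prop:cover}
With this structure, $\Sigma$ is a singly connected $k$-graph, and $\Lambda=\Gamma\backslash\Sigma$ is admissible. There is a clopen set $U\subseteq\Lambda^\infty$ such that $\A(\Gamma,\Omega)\cong\A(\Lambda,U)$.
\end{prop}
\begin{proof}
The function $n\mapsto\ell(\tau_n)$ is additive on $\NN^k$, so (B1) gives the factorisation property. Single connectedness is immediate. Each vertex of $\Lambda$ is the range of $q_n$ paths of degree $n$, and also the source of $q_n$ such paths. A connected finite directed graph with equal in- and out-degree at each vertex is strongly connected. So for admissibility it suffices to show that $\Sigma$ is connected.

Let $\delta(c,c')=s$ be a simple reflection of $W$. By thickness, their common panel lies in a third chamber $c''$. If $s$ is one of the affine generators, then $\tau_\one=sw$ with $\ell(w)<\ell(\tau_\one)$. Any $z$ with $\delta(c'',z)=w$ then satisfies $\delta(c,z)=\delta(c',z)=\tau_\one$. Otherwise $\tau_\one=ws$ with $\ell(w)<\ell(\tau_\one)$, and any $z$ with $\delta(z,c'')=w$ satisfies $\delta(z,c)=\delta(z,c')=\tau_\one$. So pointed chambers at a distance in $W$ lie in the same component of $\Sigma$. Every coset of $W$ in $\widetilde W$ contains some $\tau_n$ with $n\in\NN^k$, so $\Sigma$ is connected.

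By (B1)--(B3), the infinite paths of $\Sigma$ are the $\Cc$-charts, where $\varphi$ corresponds to the path with vertices $\varphi[n]$. A $\Cc$-chart is determined by its base vertex $\varphi(0)$ and its chamber at infinity. Two of them have the same chamber at infinity exactly when the paths have a common tail. So the covering identifies $Z(\Gamma c)\subseteq\Lambda^\infty$ with the clopen set $\Omega_c\subseteq\Omega$ of ends of infinite paths with range $c$. In the coordinates given by lifts $c_u$ of the vertices, the basic map $\lambda y\mapsto\mu y$ is a restriction of $\gamma_\mu\gamma_\lambda^{-1}\in\Gamma$. Conversely, the description by common tails shows that each element of $\Gamma$ is locally of this form.

Finally, $\Omega$ is the disjoint union of the finitely many sets $\Omega_c$ for which $c(0)$ is a given base vertex. Use Lemma~\ref{lem:room}(i) to place the corresponding sets $Z(\Gamma c)$ disjointly in $\Lambda^\infty$, and let $U$ be their union.
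\end{proof}

\subsection{Readability}

Let $v\in P$ satisfy $\chi(v)\le0$, and write $v=m-m'$ in terms of its positive and negative parts. For a pointed chamber $z$, let $G_v(z)$ be the bipartite graph with sides
\[
\{c:\delta(c,z)=\tau_m\}\qquad\text{and}\qquad\{c':\delta(c',z)=\tau_{m'}\},
\]
in which $c$ is joined to $c'$ when $\delta(c,c')=\tau_v$. By (B2) and Lemma~\ref{lem:count}, the degree is constant and positive on each side. The sides have sizes $q_m\le q_{m'}$, so Hall's theorem gives a matching that covers the first side. Choose such a matching for one $z$ in each $\Gamma$-orbit, and translate it by $\Gamma$. This defines a source-preserving injection $\Lambda^m\to\Lambda^{m'}$. We call the resulting recoding a \emph{$v$-recoding}.

\begin{lem}\label{lem:straight}
Let $\Phi$ be a $v$-recoding, and suppose that $x,x'\in\Lambda^\infty$ have the same $\Phi$-itinerary of length $T\ge1$. Let $\varphi,\varphi'$ be lifts of $x,x'$ with the same range $c_0$. Then there are charts $f,f'$ extending $\varphi,\varphi'$ such that $f[tv]=f'[tv]$ for $0\le t\le T$. Moreover, $f[v]$ is the partner of $c_0$ in the matching of $G_v(\varphi[m])$.
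\end{lem}
\begin{proof}
Put $\varphi_0=\varphi$. Lift $\Phi^{t+1}(x)$ to the path $\varphi_{t+1}$ whose tail after degree $m'$ is the tail of $\varphi_t$ after degree $m$. Put $c_t=\varphi_t[0]$. Then $\delta(c_t,c_{t+1})=\tau_v$. Since $\ell(\tau_{iv})=i\,\ell(\tau_v)$ for $i\ge0$, (B1) gives $\delta(c_t,c_{t'})=\tau_{(t'-t)v}$. For all sufficiently large $n\in\NN^k$ we have $\varphi[n]=\varphi_t[n-tv]$, so $\delta(c_t,\varphi[n])=\tau_{n-tv}$. By (B2), there is a chart $f$ with $f[tv]=c_t$ for $t\le T$ and $f[n]=\varphi[n]$ for large $n$. By (B3), it extends $\varphi$.

By unique lifting of paths, $c_{t+1}$ depends only on $c_t$ and $\Phi^t(x)(0,m)$. So the same construction for $x'$ produces the same chambers $c_t$.
\end{proof}

\begin{lem}\label{lem:wall}
Let $\varphi,\varphi'$ be lifts of $x,x'$ with the same range, and suppose that $x(0,j\one)\ne x'(0,j\one)$. Then there exist $\alpha\in R^+$, an integer $h$ with $1\le h\le\alpha(j\one)$, and an alcove $a\subseteq\Cc$ with a panel on $\{\alpha=h\}$, such that any charts extending $\varphi$ and $\varphi'$ agree on $a$ and agree nowhere outside $\{\alpha\le h\}$.
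\end{lem}
\begin{proof}
Since $\Sigma$ is singly connected, $\varphi[j\one]\ne\varphi'[j\one]$. On a minimal gallery from $a_0$ to $a_0+j\one$, let $a'$ be the first alcove on which $\varphi$ and $\varphi'$ differ. Let $a$ be its predecessor, and let $\{\alpha=h\}$ be the wall between them. The only half-apartment containing $a$ but not $a'$ is $\{\alpha\le h\}$. Now apply (B3).
\end{proof}

\begin{prop}\label{prop:read}
If $k\ge2$ and $\Delta$ is not of type $\tilde A_2$, then $\Lambda$ is readable.
\end{prop}
\begin{proof}
For each $\alpha\in R^+$, choose $v_\alpha$ as in Lemma~\ref{lem:directions}, and choose a $v_\alpha$-recoding. Suppose that $x,x'$ have the same itineraries of length $T=\max_\alpha\alpha(j\one)$, but that $x(0,j\one)\ne x'(0,j\one)$. Lift them with the same range, and take $\alpha$ and $h$ from Lemma~\ref{lem:wall}. Lemma~\ref{lem:straight} gives charts extending the lifts that agree on $a_0+Tv_\alpha$. But $\alpha>T\ge h$ on the interior of this alcove, a contradiction.
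\end{proof}

\subsection{Routability}

Fix a $\Cc$-chart $\psi$. For a convex set $K\supseteq\Cc$, let $\Ee(K)$ be the set of $K$-charts extending $\psi$. Call a wall \emph{new for $K$} if it cuts $K$ but not $\Cc$. If $K$ has finitely many new walls, then $\Ee(K)$ is finite. By Lemma~\ref{lem:count}, the uniform measures on these finite sets are compatible under restriction. So they define a probability measure on every $\Ee(K)$, which we also call uniform.

Choose a minimal gallery of Weyl chambers $\Cc=D_0,D_1,\dots,D_r=-\Cc$. List $R^+$ as $\beta_1,\dots,\beta_r$, where $\{\beta_i=0\}$ separates $D_{i-1}$ from $D_i$.

\begin{lem}\label{lem:fold}
There are measurable maps $(f,g)\mapsto f_i$ from $\Ee(\Ap)^2$ to $\Ee(\Ap)$, for $0\le i\le r$, such that:
\begin{enumerate}[(i)]
\item $f_0=f$ and $f_r=g$;
\item $f_{i-1}$ and $f_i$ agree on $\{\beta_i\ge0\}$; and
\item if $f$ and $g$ are independent and uniform, then each $f_i$ is uniform.
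\end{enumerate}
\end{lem}
\begin{proof}
Put $K_i=\bigcap_{l>i}\{\beta_l\ge0\}$ and $K_i'=\bigcap_{l\le i}\{\beta_l\ge0\}$. Both contain $\Cc$, and no wall is new for both. We have $D_i\subseteq K_i$ and $-D_i\subseteq K_i'$, so $\conv(K_i\cup K_i')=\Ap$.

For $t\in\NN$, put $K=K_i\cap(\Cc-t\one)$ and $K'=K_i'\cap(\Cc-t\one)$. The restriction map
\[
\Ee(\conv(K\cup K'))\to\Ee(K)\times\Ee(K')
\]
is injective by (B3). The new walls for $\conv(K\cup K')$ are those for $K$ together with those for $K'$. So the two sides have the same size, by Lemma~\ref{lem:count}. Letting $t\to\infty$, we see that $\Ee(\Ap)\to\Ee(K_i)\times\Ee(K_i')$ is a measure-preserving bijection.

Define $f_i$ to agree with $g$ on $K_i$ and with $f$ on $K_i'$. This gives (i) and (iii). The charts $f_{i-1}$ and $f_i$ agree on $K_{i-1}\cup K_i'$, which contains $D_{i-1}\cup(-D_i)$. The only root that is nonnegative on both of these Weyl chambers is $\beta_i$. So (ii) follows from (B3).
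\end{proof}

\begin{prop}\label{prop:route}
If $k\ge2$ and $\Delta$ is not of type $\tilde A_2$, then $\Lambda$ is routable.
\end{prop}
\begin{proof}
Let $j$ and $\kappa$ be given, and put $n=j\eps_1$. Choose $v_i$ for $\beta_i$ as in Lemma~\ref{lem:directions}, and put $T_0=\max_i\beta_i(n)$. The routes will visit only the positions $p=-n+tv_i$ with $0\le t\le T_0$. Choose $N=O(j)\one$ such that, at each of these positions, $N-p$ dominates the positive and negative parts of every $v_i$.

For each vertex $u$ of $\Lambda$, fix a lift $z$ and an infinite path with range $z$. Paths with source $u$ correspond bijectively to their lifts with source $z$, and hence to the ranges of those lifts. So we can describe routes as sequences of pointed chambers.

Let $(\lambda,\eta)$ be a token with $s(\eta)=u$. Let $c$ and $c^*$ be the pointed chambers corresponding to $\lambda\eta$ and $\kappa(\lambda)\eta$. Let $\psi$ be the lift of $\eta$ followed by the fixed infinite path, so that $\psi[N]=z$. Choose three independent charts $f,f^*,g$ extending $\psi$, as follows. The chart $g$ is uniform; $f$ is uniform subject to $f[-n]=c$; and $f^*$ is uniform subject to $f^*[-n]=c^*$.

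Form the charts $f_i$ from $(f,g)$ by Lemma~\ref{lem:fold}. For $i=1,\dots,r$ in turn, the token travels out along $f_{i-1}[-n+tv_i]$ for $t=0,\dots,T_0$. It then returns along $f_i[-n+tv_i]$ for $t=T_0,\dots,0$. The two legs join up because $\beta_i(-n+T_0v_i)\ge0$. This leads from $c$ to $g[-n]$. The second half of the route is the reverse of the same construction for $(f^*,g)$, and it ends at $c^*$.

At position $p$ the corresponding path has degree $N-p$, which is the same for all tokens. Consecutive chambers lie in a single chart together with $z$. So conditions (a) and (b) of Definition~\ref{dfn:routable} hold, with $T=4rT_0$.

For (c), consider a time in the first half at which the token is at $f_i[p]$. For fixed $\eta$, distinct tokens have distinct chambers $c$, and a uniform $f$ takes each of the $q_n$ possible values of $f[-n]$ with equal probability. So Lemma~\ref{lem:fold}(iii) bounds the contribution of these tokens to the load at a chamber $c'$ by $q_n\Pr(g[p]=c')$. Now sum over the $q_N$ choices of $\eta$ with source $u$. If $\eta$ is chosen uniformly, then $g[p]$ is uniform among the $q_{N-p}$ chambers $c'$ with $\delta(c',z)=\tau_{N-p}$, by Lemma~\ref{lem:count}. Hence the load is at most
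\[
q_nq_N/q_{N-p}=e^{\chi(n+p)}\le1,
\]
because $n+p$ is a nonnegative multiple of some $v_l$. Since $\kappa$ is injective, the same argument applies to the second half.
\end{proof}

\section{$\tilde A_2$-buildings and $\tilde A_2$-groups}\label{sec:A2}

Now suppose that $\Delta$ has type $\tilde A_2$, so that all its parameters equal some $q\ge2$. The positive roots are $\alpha_1$, $\alpha_2$ and $\alpha_1+\alpha_2$, where $\alpha_i(n)=n_i$. Here $\chi=2(\log q)(\alpha_1+\alpha_2)$, so no direction with $\chi\le0$ ever crosses a wall of the highest root upwards. Both arguments above therefore fail for that root. We replace them using the fact that the vertex links and the building at infinity are projective planes. Throughout, $v=\eps_1-\eps_2$, so that $\chi(v)=0$.

\subsection{Readability and routability}

\begin{prop}\label{prop:readA2}
If $\Delta$ has type $\tilde A_2$, then $\Lambda$ is readable.
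\end{prop}
\begin{proof}
By Lemma~\ref{lem:count}, each graph $G_v(z)$ is $q$-regular, so it has two disjoint perfect matchings. These give $v$-recodings $\Phi_1$ and $\Phi_2$. Let $\Phi_3$ be a $(-v)$-recoding. Suppose that $x,x'$ have the same itineraries of length $T=2j$ under all three, but that $x(0,j\one)\ne x'(0,j\one)$. Take lifts $\varphi,\varphi'$ with the same range, and take $\alpha$, $h$ and $a$ from Lemma~\ref{lem:wall}. Since $\alpha_1(v)=\alpha_2(-v)=1$, the proof of Proposition~\ref{prop:read} rules out $\alpha=\alpha_1$ and $\alpha=\alpha_2$. So $\alpha=\alpha_1+\alpha_2$.

For $i=1,2$, let $f_i,f_i'$ be the charts that Lemma~\ref{lem:straight} provides for $\Phi_i$. They agree on $a_0$, on $a_0+Tv$ and on $a$. By (B3), they therefore agree on
\[
\{0\le\alpha_1\le T+1,\quad -T\le\alpha_2\le1,\quad 0\le\alpha\le h\}.
\]
This set contains the vertices $y=h\eps_1$ and $y+v$. Consider the following vertices in the link of $\varphi(y)=\varphi'(y)$:
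\[
p=\varphi(y+\eps_1),\qquad p'=\varphi'(y+\eps_1),\qquad l_i=f_i(y+v)=f_i'(y+v).
\]
The vertices $y$, $y+\eps_1$ and $y+v$ span an alcove, so each $l_i$ is incident with both $p$ and $p'$. We have $p\ne p'$ because $\alpha(y+\eps_1)>h$. Since the link is a projective plane, $l_1=l_2$.

Thus $f_1$ and $f_2$ agree on $\Cc$ and at $y+v$. By (B3), they agree on $\{\alpha_1\ge0,\ \alpha_2\ge-1,\ \alpha\ge0\}$, which contains $a_0+v$. So $f_1[v]=f_2[v]$, contradicting the disjointness of the two matchings.
\end{proof}

\begin{prop}\label{prop:routeA2}
If $\Delta$ has type $\tilde A_2$, then $\Lambda$ is routable.
\end{prop}
\begin{proof}
We take $N=0$. As before, we fix a lift $z$ of a vertex $u$, and describe paths with source $u$ by pointed chambers. For $0\le t\le j$, let
\[
V_t=\{c:\delta(c,z)=\tau_{(j-t)\eps_1+t\eps_2}\}.
\]
Join $c\in V_t$ to $c'\in V_{t+1}$ if $\delta(c,c')=\tau_v$. By (B2), joined chambers lie in a chart with $z$, so they satisfy Definition~\ref{dfn:routable}(b). By Lemma~\ref{lem:count}, the graph between consecutive layers is $q$-regular. A \emph{zigzag} is a walk of $j$ steps from $V_0$ to $V_j$, followed by a walk of $j$ steps back to $V_0$. Exactly $q^{2j}$ zigzags pass through a given chamber at a given time.

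Fix a $\Cc$-chart $\psi$ with $\psi[0]=z$. In the link of $o=\psi(0)$, the chamber $z$ is a flag consisting of a point $p=\psi(\eps_1)$ and a line $l=\psi(\eps_2)$. For $c\in V_0$, choose a chart $f$ extending $\psi$ with $f[-j\eps_1]=c$. Then $f(-\eps_1)$ is a line that does not pass through $p$. By (B3) it depends only on $c$. Call the point in which it meets $l$ the \emph{class} of $c$. By Lemma~\ref{lem:count}, there are $q$ classes, each of size $q^{2j-1}$.

We claim that chambers $c,c'\in V_0$ of different classes are joined by a zigzag. Let $f,f'$ be their charts. The images of the ray through $-\eps_1$ define two distinct lines $\xi,\xi'$ of the projective plane at infinity. Let $\zeta$ be their common point. The germ of $\zeta$ at $o$ is the common point of $f(-\eps_1)$ and $f'(-\eps_1)$. It does not lie on $l$, because the classes differ. So the sectors at $o$ representing the flags $(\zeta,\xi)$ and $(\zeta,\xi')$ both have germs opposite to $z$. By (B4), there are charts $g,g'$ that extend $\psi$ and map $-\Cc$ onto these sectors. They satisfy
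\[
g(-j\eps_1)=f(-j\eps_1),\qquad g'(-j\eps_1)=f'(-j\eps_1),\qquad g(-j\eps_2)=g'(-j\eps_2).
\]
By (B3), $g[-j\eps_1]=c$, $g'[-j\eps_1]=c'$ and $g[-j\eps_2]=g'[-j\eps_2]$. So the chambers $g[-j\eps_1+tv]$ and $g'[-j\eps_1+tv]$, for $0\le t\le j$, form the required zigzag. Fix one zigzag for each ordered pair of chambers of different classes.

A token travelling from $c$ to $c^*$ now follows three zigzags.
\begin{itemize}
\item If $c$ and $c^*$ have different classes, it travels $c\to c_1\to c_2\to c^*$. Here $c_1$ is uniform in the class of $c^*$, and $c_2$ is independent and uniform in the class of $c$.
\item If they have the same class, it travels $c\to c_1\to c^*$, with $c_1$ uniform in some other class. It then follows a uniformly random walk to $V_j$ and retraces it.
\end{itemize}
Tokens have distinct starting points and distinct destinations, and at most $q^{2j-1}$ start in any one class. So at each of the three stages, a given fixed zigzag is used with total probability at most $2q^{1-2j}$. The fixed zigzags thus contribute at most $2q$ to any load. The retraced walks contribute at most $1$, by regularity. This verifies Definition~\ref{dfn:routable}, with $T=6j$.
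\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:cover}, $\A(\Gamma,\Omega)\cong\A(\Lambda,U)$ with $\Lambda$ admissible. This group is infinite, simple and finitely generated, by Lemmas \ref{lem:room} and~\ref{lem:fg}. If $k\ge2$, then $\Lambda$ is readable and routable by Propositions \ref{prop:read}, \ref{prop:route}, \ref{prop:readA2} and~\ref{prop:routeA2}. So Theorem~\ref{thm:criterion} gives property~(T).

If $k=1$, then $\Lambda$ defines an irreducible one-sided shift of finite type on a Cantor set. The topological full group of such a shift has the Haagerup property \cite[\S6]{Ma}, so its infinite subgroup $\A(\Lambda,U)$ does not have property~(T).
\end{proof}

\subsection{The $2$-graph of an $\tilde A_2$-group}

A triangle presentation $\Tt$ on a finite projective plane defines a group $\Gamma_\Tt$. This group acts on a thick $\tilde A_2$-building by type-rotating automorphisms, freely and transitively on the vertices \cite{CMSZ}. Let $\Lambda_\Tt$ be the associated $2$-graph of \cite[\S5]{BKPS}, which is that of Robertson and Steger \cite[\S7]{RS1}.

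\begin{cor}\label{cor:triella}
For every triangle presentation $\Tt$, the group $\A(\Lambda_\Tt,\Lambda_\Tt^\infty)$ is an infinite simple group with property~(T).
\end{cor}
\begin{proof}
The infinite paths of $\Lambda_\Tt$ are the sectors based at the identity vertex, so $\Lambda_\Tt^\infty=\Omega$. Let $c:\Lambda_\Tt\to\Gamma_\Tt$ be the essential cocycle of \cite[\S5]{BKPS}. The basic map $\lambda y\mapsto\mu y$ is a restriction of $c(\mu)c(\lambda)^{-1}$. Each element of $\Gamma_\Tt$ is locally of this form, because two sectors with the same chamber at infinity share a subsector. Hence $\A(\Lambda_\Tt,\Lambda_\Tt^\infty)=\A(\Gamma_\Tt,\Omega)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{rmk}\label{rmk:new}
In type $\tilde A_2$, none of the groups in Theorem~\ref{thm:main} is a Brin--Thompson group. Each vertex of $\Lambda$ is the range of $q^2$ edges of each colour. So, as in \cite{RS2}, giving every cylinder the mass $1\in\ZZ/(q^2-1)$ defines a nonzero finitely additive measure on clopen sets that is invariant under partial symmetries. The groupoid of $nV$ has no such measure, because each of its clopen sets is a disjoint union of two copies of itself. A minimal groupoid of germs is determined by its alternating group \cite[\S3]{Ne}, so the groups are not isomorphic.
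\end{rmk}

\begin{rmk}\label{rmk:open}
Our methods leave several questions open.
\begin{enumerate}[(i)]
\item We assumed that pointwise stabilisers of chambers are trivial, so that $\Gamma\backslash\Sigma$ is a $k$-graph. Does Theorem~\ref{thm:main} hold for all cocompact lattices?
\item Are readability and routability necessary in Theorem~\ref{thm:criterion}? Is there a combinatorial characterisation of the admissible $k$-graphs whose groups have property~(T)?
\item Theorem~\ref{thm:harmonic} is not effective. Can one give explicit Kazhdan constants for the groups of Corollary~\ref{cor:triella}?
\end{enumerate}
\end{rmk}

\end{document}
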